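\documentclass[12pt]{article}
\usepackage[a4paper,total={6in,9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\DeclarePairedDelimiter\bra{\langle}{\rvert}
\DeclarePairedDelimiter\ket{\lvert}{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\title{Bias preservation and a fault-tolerance threshold\\ for circuits of dissipative cat qubits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider arbitrary circuits of dissipative cat qubits, described by the time-dependent Lindblad equations of the CNOT, Toffoli and Zeno gates. The noise is any weak polynomial perturbation, and may couple the modes to each other and to an environment with memory. We prove that such a circuit agrees with a qubit circuit having only phase errors, up to $e^{-c\alpha^2}$ per mode and per unit time. For a class of noise containing loss, heating, dephasing and linear crosstalk, the phase errors satisfy the locality condition of fault-tolerance theory, uniformly in the photon number $\alpha^2$ and in the size of the circuit. Given cat-state preparations and parity measurements with a small constant error, it follows that there is a threshold in $\kappa_1/\kappa_2$. Below it, arbitrarily long quantum computations are possible with logarithmic photon number and without active correction of bit flips.
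\end{abstract}

\section*{Introduction}

An idle dissipative cat qubit is a bosonic mode evolving under
\begin{equation}\label{eq:idle}
\dot\rho=\kappa_2D[a^2-\alpha^2](\rho)+\kappa_1D[a](\rho),\qquad
D[L](\rho)=L\rho L^\dagger-\tfrac12\{L^\dagger L,\rho\}.
\end{equation}
The first term confines the state to the span of the coherent states $\ket{\pm\alpha}$, which carry the two values of a bit~\cite{M14,ASR}. The second is photon loss. Perturbative and instanton calculations predict that transitions between $\ket\alpha$ and $\ket{-\alpha}$ are exponentially rare in $\alpha^2$~\cite{Dub,Carde}. Liang and Robin~\cite{LR} recently proved this for~\eqref{eq:idle}: when $\kappa_1/\kappa_2$ is small and $\alpha$ is large, the slow decay rate is $O(\kappa_1\alpha^62^{-\alpha^2/4})$.

The purpose of this protection is to compute. Guillaud and Mirrahimi~\cite{GM19}, adapting an idea of Puri et al.~\cite{Puri}, designed CNOT and Toffoli gates that move the confining dissipators in time, and proposed to correct only phase errors, with a repetition code. This architecture rests on two claims. First, bit flips remain exponentially rare while many noisy modes interact. Second, the remaining errors are weak and local enough to be corrected. The evidence for both is perturbative or numerical~\cite{GM21,Cham,LeR,LeRR}. Rigorous perturbation bounds for such semigroups~\cite{GMR} control the total error and do not exhibit the bias. A threshold theorem for bosonic modes is known for GKP codes~\cite{MMY}, under a Markovian noise model.

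It is not obvious that the architecture should have a threshold at all. The phase-flip rate is $\kappa_1\alpha^2$, and for this reason it is argued in~\cite{GM21} that there is none. Keeping the phase error per gate small as $\alpha\to\infty$ requires gates of duration proportional to $\alpha^{-2}$. Such gates leave the modes outside the code space, which correlates the errors in space and time. To be able to neglect this leakage, one is led to gate and refreshing times of order $1/\kappa_2$~\cite{LeR}.

In this paper we prove both claims, for gates of duration $\tau/(\kappa_2\alpha^2)$ with $\tau$ a large constant. Section~1 defines the model. In Section~2 we show that every circuit is exponentially close to a qubit circuit with only phase errors (Theorem~\ref{thm:bias}). In Section~3 we show that these errors are local, uniformly in $\alpha$, with the leakage fully included (Theorem~\ref{thm:local}). In Section~4 we deduce thresholds for universal computation and for the nearest-neighbour repetition cat code (Theorems~\ref{thm:univ} and~\ref{thm:memory}).

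We use the shifted Fock basis of~\cite{Cham} and the a posteriori truncation estimate of~\cite{ERR}. The idea of combining an exponential weight with a cutoff of order $\alpha^2$ comes from~\cite{LR}. In place of spectral theory, we let the weight depend on the mode and on time, and propagate it backwards through the circuit. Joint faults are then bounded by analytic continuation in the noise couplings.

The results have three limitations. They concern the usual effective model, in which the buffer modes have been eliminated. Preparations and parity measurements are primitives with error probability $p$, as in~\cite{GM21,LeR}; the thresholds assume that $p$ stays below a constant as $\alpha$ grows, and we do not derive this from a master equation. Finally, no constant is optimized.

\section{Functional spaces and circuits}

Let $\mathcal H=L^2(\mathbb R)$, with position $q=(a+a^\dagger)/2$, number operator $N$ and parity $J=e^{i\pi N}$. Write $\mathsf D_\alpha=e^{\alpha(a^\dagger-a)}$. We identify $\mathbb C^2\otimes L^2(\mathbb R_+)$ with $\mathcal H$ through $\ket x\otimes f\mapsto J^xf$, $x\in\{0,1\}$. The first factor is \emph{the qubit} of the mode. Its Pauli operators are $Z=\operatorname{sign}q$ and $X=J$, and $\ket\pm$ are the eigenvectors of $X$.

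We work on $\mathcal H^{\otimes n}\otimes\mathcal E$, where the environment $\mathcal E$ has any finite dimension. From now on the unit of time is $1/(\kappa_2\alpha^2)$, and $A_j=a_j/\alpha$. To avoid a known deterministic phase in the gates, we take $\alpha^2$ to be an even integer. Two integers $k\geq1$ and $\Delta\geq4$ are fixed. Constants $C$ depend only on $k$ and $\Delta$ and may change from line to line.

\paragraph{Gates.}
A circuit has $T\geq1$ layers, each of duration $2\tau$. In each layer the modes are partitioned into blocks $B$ of at most three modes, and mode $j$ has a jump operator $L_j$. The first half of the layer is a refreshing period, with
\begin{equation}\label{eq:stab}
L_j=\alpha(A_j^2-1)
\end{equation}
and no Hamiltonian. For $t\in[0,2\tau]$, put $u=\max(t/\tau-1,0)$. In the second half, each block performs one of the following gates~\cite{M14,GM19}.
\begin{itemize}
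\item A \emph{diagonal gate} $e^{-i\varphi(Z)}$, where $\varphi$ is a real multilinear polynomial with $|\varphi|\leq\pi$ on $\{\pm1\}^B$. The jump operators remain~\eqref{eq:stab}, and $H_B=\tau^{-1}\varphi(\re A)$. This covers the identity, $Z$ and CCZ.
\item A \emph{NOT gate} on a target $j$ with zero, one or two controls ($X$, CNOT, Toffoli). Let $\chi(z)=\prod_i(1-z_i)/2$, the product being over the controls. The controls keep~\eqref{eq:stab}, and
\[
L_j=\alpha\bigl(A_j^2-1-(e^{2\pi iu}-1)\chi(A)\bigr),\qquad
H_B=-\frac\pi\tau\,\chi(\re A)\,(a_j^\dagger a_j-\alpha^2).
\]
\end{itemize}

\paragraph{Measurements and preparations.}
Before, between and after the layers, each mode may be measured, and may then be prepared afresh. A measurement is a projective measurement of $J$ whose outcome is misreported with probability $p$. A preparation replaces the mode by the normalization of $\mathsf D_\alpha\phi$ (for $\ket0$) or of $(1+J)\mathsf D_\alpha\phi$ (for $\ket+$). Here $\phi$ is any unit vector with $\langle\phi,e^N\phi\rangle\leq e$, ideally the vacuum. With probability $p$, the factor $1+J$ is replaced by $1-J$. All these errors are independent. The blocks, measurements and preparations are scheduled in advance. The gates may depend on the record $y$ of reported outcomes, through perfect and instantaneous classical processing.

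\paragraph{Noise.}
The generator in a layer is
\begin{equation}\label{eq:master}
\mathcal L(t)=\sum_jD[L_j]-i\sum_B[H_B,\cdot\,]
+\sum_\nu\epsilon_\nu\Bigl(D[\alpha g_\nu(A)]-i[\alpha^2h_\nu(A),\cdot\,]\Bigr).
\end{equation}
The last sum is finite. The symbols $g_\nu,h_\nu$ are polynomials of degree at most $\Delta$ in $(z_j,\bar z_j)_{j\in S_\nu}$, where $1\leq|S_\nu|\leq k$. They are quantized in normal order, and $h_\nu(A)$ is symmetric. Their coefficients are operators on $\mathcal E$ of norm at most $1$, piecewise continuous in time, and may depend on $\alpha$ and on the record. Any Hamiltonian of $\mathcal E$ alone is absorbed in this time dependence. The sets $S_\nu$ and numbers $\epsilon_\nu\geq0$ are fixed for each layer.

The noise has \emph{strength} $\epsilon$ if $\sum_{\nu:\,j\in S_\nu}\epsilon_\nu\leq\epsilon$ for every $j$. No geometry is assumed. The noise is \emph{gentle} if, in addition, whenever all $|z_j|=1$,
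\begin{equation}\label{eq:gentle}
\|g_\nu\|\leq\alpha^{-1},\qquad\|h_\nu\|\leq\alpha^{-2},\qquad
\|\partial_{z_j}h_\nu\|,\ \|\partial_{\bar z_j}h_\nu\|\leq\alpha^{-1}.
\end{equation}

\begin{remark}\normalfont
The following processes are gentle, with $\epsilon_\nu$ equal to the physical rate divided by $\kappa_2$, up to a numerical factor: loss ($g=z/\alpha$), heating ($g=\bar z/\alpha$), dephasing ($g=|z|^2-1$), detuning and hopping ($h=\alpha^{-2}\re(\bar z_iz_j)$), and dispersive coupling to two-level defects. So are Kerr and cross-Kerr terms whose mean frequency shift is compensated ($h=(|z_i|^2-1)(|z_j|^2-1)$). General noise also includes uncompensated Kerr terms, and loss up to $\kappa_1/\kappa_2=\epsilon\alpha^2$.
\end{remark}

For arbitrary polynomials, \eqref{eq:master} need not determine a unique trace-preserving evolution. We therefore compress every Hamiltonian and jump operator to at most $\Lambda$ photons per mode. For each circuit, noise and $\alpha$, our results hold for all sufficiently large $\Lambda$, with constants independent of $\Lambda$. They thus pass to every limit point as $\Lambda\to\infty$.

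An \emph{input} is a unit vector $\psi\in(\mathbb C^2)^{\otimes n}$. The modes start in the normalization of $\sum_x\psi_x\bigotimes_j\ket{(-1)^{x_j}\alpha}$, and $\mathcal E$ starts in a fixed pure state. The \emph{output} $\rho_{\rm out}$ is the final joint state of the record and the $n$ qubits.

\section{Suppression of bit flips}

\subsection{Main result}

A \emph{dephased execution} of a circuit is the following process on $n$ two-level systems. The gates are perfect. With probability $p$, an outcome is misreported or $\ket-$ is prepared instead of $\ket+$. Just before the gates of each layer, the qubits interact with an auxiliary system through an isometry
\begin{equation}\label{eq:diag}
\sum_{x\in\{0,1\}^n}\ket x\bra x\otimes V(x),
\end{equation}
which may depend on the record. The auxiliary system is kept from one layer to the next. Such a process contains no bit flips.

\begin{theorem}[Bias preservation]\label{thm:bias}
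There exist an absolute constant $c>0$ and $\alpha_0,\tau_0,\epsilon_0>0$, depending only on $k,\Delta$, with the following property. Let $\alpha\geq\alpha_0$, $\tau\geq\tau_0$ and $p\in[0,1]$. For every circuit and every noise of strength $\epsilon\leq\epsilon_0$, there is a dephased execution whose output $\sigma_{\rm out}$ satisfies, for every input,
\[
\|\rho_{\rm out}-\sigma_{\rm out}\|_1\leq nT\tau\,e^{-c\alpha^2}.
\]
\end{theorem}

In particular, a circuit of $X$, CNOT and Toffoli gates computes its Boolean function on the signs of the $q_j$, except with probability $nT\tau e^{-c\alpha^2}$. For $k\geq3$ the Hamiltonians of the NOT gates may even be omitted, since this is a perturbation of strength $O(1/\tau)$.

\subsection{Shifted Lindbladian and reduced model}

Fix a layer and $x\in\{0,1\}^n$. Let $z_j=(-1)^{x_j}$, except that $z_j=(-1)^{x_j}e^{i\pi u\chi(z)}$ when $j$ is the target of a NOT gate. Note that $\chi(z)\in\{0,1\}$. Let $\gamma(x)$ be the sum of $\varphi(z)$ over the diagonal gates and of $\pi\alpha^2\chi(z)$ over the NOT gates.

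Introduce $n$ \emph{gauge modes} $b_j$, and write $N_j=b_j^\dagger b_j$ and $N_S=\sum_{j\in S}N_j$. For a finite Fock vector $\phi$ of these modes, set
\[
W(t)\bigl(\ket x\otimes\phi\bigr)=e^{-iu\gamma(x)}\Bigl(\bigotimes_jz_j^{\,N}\mathsf D_\alpha\Bigr)\phi\in\mathcal H^{\otimes n}.
\]
The map $W$ is a tensor product over the blocks and acts trivially on $\mathcal E$. It satisfies the exact relations
\[
A_jW=Wz_j(1+b_j/\alpha),\qquad A_j^\dagger W=W\bar z_j(1+b_j^\dagger/\alpha),\qquad W(2\tau)=W(0)U,
\]
where $U$ is the product of the ideal gates. The last relation uses that $\alpha^2$ is even. Hence, on finite Fock matrices,
\begin{equation}\label{eq:intertwine}
\mathcal L(W\sigma W^\dagger)-\dot W\sigma W^\dagger-W\sigma\dot W^\dagger=W\mathcal L^s(\sigma)W^\dagger .
\end{equation}
The Lindbladian $\mathcal L^s$ is obtained by substituting $z_j(1+b_j/\alpha)$ for $A_j$, which preserves normal order, and by replacing $H_B$ with
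\begin{equation}\label{eq:Hs}
H_B^s=\frac{\varphi(\re A)-\varphi(z)}\tau
\quad\text{or}\quad
H_B^s=-\frac\pi\tau\bigl(\chi(\re A)-\chi(z)\bigr)\bigl(\alpha(b_j+b_j^\dagger)+N_j\bigr),
\end{equation}
according to the type of gate. All operators in $\mathcal L^s$ are diagonal in $x$.

Let $M=\lfloor\mu^2\alpha^2\rfloor$, where the absolute constant $\mu\in(0,1/5]$ is fixed in Lemma~\ref{lem:weight}. Define $\mathcal L_M$ by compressing each $b_j$ to $N_j\leq M$ in the normally ordered Hamiltonians and jump operators of $\mathcal L^s$.

The \emph{reduced model} starts from $\psi$ and the gauge vacuum. In each layer it evolves under $\mathcal L_M$ and then applies $U$. Its measurements are measurements of $X$. Its preparations reset the qubit, and reset the gauge mode to the normalized truncation $\phi_M$ of $\phi$. The reduced model is a dephased execution. Its auxiliary system consists of the gauge modes, $\mathcal E$, and the emitted fields, which are made explicit in~\eqref{eq:dilation}.

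\begin{lemma}\label{lem:iso}
Let $\alpha$ be large and $ne^{-\alpha^2/2}\leq1$. On the subspace where all $N_j\leq M+2\Delta$, we have $\|W(t)\|\leq C$. Moreover, each single-mode factor of $W(0)$ is within $Ce^{-\alpha^2/2}$ of $I_{\mathbb C^2}\otimes\iota$, where $\iota$ is an isometry into $L^2(\mathbb R_+)$.
\end{lemma}
\begin{proof}
Let $P$ project onto at most $M+2\Delta$ quanta. Its range is invariant under $b$, and $\|bP\|\leq\alpha/4$. Since $1_{q<0}\leq e^{-4\alpha q}$,
\[
P\mathsf D_\alpha^\dagger1_{q<0}\mathsf D_\alpha P
\leq e^{-2\alpha^2}Pe^{-2\alpha b^\dagger}e^{-2\alpha b}P\leq e^{-\alpha^2}.
\]
The second claim follows, with $\iota$ the polar part of $1_{q>0}\mathsf D_\alpha P$. We also get $\|P\mathsf D_\alpha^\dagger J\mathsf D_\alpha P\|\leq2e^{-\alpha^2/2}$.

If $x$ and $x'$ differ on a block, then $z_j(x)=-z_j(x')$ for some $j$ in that block. For a NOT gate, take a control on which they differ, or the target if there is none. Each block therefore contributes a factor at most $1+14e^{-\alpha^2/2}$ to $\|W^\dagger W\|$.
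\end{proof}

\subsection{Time-dependent exponential weights}

For $\theta\in[0,1]^n$, set
\[
|\theta|=\sum_j\theta_j,\qquad G_\theta=\exp\Bigl(\sum_j\theta_jN_j\Bigr),\qquad
O_{\pm\theta}=G_\theta^{\pm1/2}OG_\theta^{\mp1/2}.
\]
Consider any equation $\dot\sigma=K\sigma+\sigma K^\dagger+\sum_iL_i\sigma L_i^\dagger$ on the truncated space, and define
\[
\mathcal Q_\theta=2\re K_\theta+\sum_i(L_i)_\theta^\dagger(L_i)_\theta .
\]
For a positive solution, differentiating $\Tr(G_{\theta(t)}\sigma(t))$ shows that
\begin{equation}\label{eq:gronwall}
\mathcal Q_{\theta(t)}+\sum_j\dot\theta_jN_j\leq E(t)
\quad\Longrightarrow\quad
\Tr\bigl(G_{\theta(t)}\sigma(t)\bigr)\leq e^{\int_0^tE}\,\Tr\bigl(G_{\theta(0)}\sigma(0)\bigr),
\end{equation}
where $E$ is a scalar function. In the Lindblad case $K=-iH-\frac12\sum_iL_i^\dagger L_i$. A Hamiltonian $H$ and a dissipator $D[L]$ then contribute to $\mathcal Q_\theta$ the terms
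\begin{equation}\label{eq:contrib}
i(H_{-\theta}-H_\theta)\qquad\text{and}\qquad\re\bigl[(L_\theta-L_{-\theta})^\dagger L_\theta\bigr].
\end{equation}
We write $K_\nu$ and $L_\nu$ for the part of $K$ and the jump operator coming from the noise term $\nu$ of $\mathcal L_M$. For a unit vector $\phi$, we put $\bar N_S=\langle\phi,N_S\phi\rangle$.

\begin{lemma}\label{lem:weight}
Let $\mu$ be small enough. Let $\theta\in[0,1]^n$ have a constant value $\theta_B$ on each block, and put $\theta_\nu=\max_{j\in S_\nu}\theta_j$. For all $x$ and $t$, the contributions of the terms of $\mathcal L_M$ to $\mathcal Q_\theta$ obey the following bounds.
\begin{enumerate}
\item[(a)] The dissipators $D[L_j]$, $j\in B$, contribute at most $-\frac18\theta_BN_B$.
\item[(b)] $H_B^s$ contributes at most $C\tau^{-1}\theta_B(N_B+1)$. Moreover,
\[|\langle\phi,(H_B^s)_\theta\phi\rangle|\leq C\tau^{-1}\sqrt{\bar N_B(\bar N_B+1)}.\]
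\item[(c)] A noise term contributes at most $C\epsilon_\nu\theta_\nu\alpha^2$.
\item[(d)] A gentle term contributes at most $C\epsilon_\nu\theta_\nu(N_{S_\nu}+1)$. If $K_\nu$ and $L_\nu$ are both multiplied by $\zeta\in\mathbb C$, it contributes at most $C\epsilon_\nu(1+|\zeta|^2)(N_{S_\nu}+1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The symbol of $L_j$ vanishes at $z$. Hence $L_j=\ell_j+\ell_j'$, where $\ell_j$ is linear in the $b_i$, $i\in B$, and $\ell'_j$ is quadratic in the $b_i$ with coefficients $O(1/\alpha)$. No creation operator appears. Since $\|b_i\|\leq\mu\alpha$, we have $\|\ell'_j\phi\|=O(\mu\bar N_B^{1/2})$.

The coefficient matrix of $(\ell_j)_{j\in B}$ has diagonal entries of modulus $2$. It has at most two other nonzero entries, both in the row of the target and of modulus at most $1$. Thus
\[
\sum_{j\in B}\|\ell_j\phi\|^2\geq(2-\sqrt2)^2\bar N_B\geq\bar N_B/3.
\]
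As $(L_j)_{\pm\theta}=e^{\mp\theta_B/2}\ell_j+e^{\mp\theta_B}\ell'_j$, the expectation of the contribution~\eqref{eq:contrib} is
\[
-(1-e^{-\theta_B})\sum_{j\in B}\|\ell_j\phi\|^2+O(\mu\theta_B\bar N_B)
\leq\bigl(-\tfrac16+O(\mu)\bigr)\theta_B\bar N_B.
\]
The implied constants are absolute, and this fixes $\mu$.

(b)--(d) Let $\mathsf m$ be a normally ordered monomial of degree $r\geq1$ in the truncated modes of a set $S$, tensored with a contraction on $\mathcal E$. Then
\begin{equation}\label{eq:monomial}
\|\mathsf m\|\leq\alpha^r,\quad
\|\mathsf m\phi\|\leq\alpha^{r-1}\sqrt{\bar N_S+1},\quad
|\langle\phi,\mathsf m\phi\rangle|\leq\alpha^{\max(r-2,0)}\sqrt{\bar N_S(\bar N_S+1)}.
\end{equation}
For the last bound, let the outer factors act on the two copies of $\phi$. By normal ordering, at least one of them acts as an annihilation operator. Furthermore, $\mathsf m_{\pm\theta}$ equals $\mathsf m$ times a scalar $1+O(\max_S\theta_j)$.

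By~\eqref{eq:Hs}, $H_B^s$ has no constant term, and its coefficients of degree $r\geq1$ are $O(\tau^{-1}\alpha^{-\max(r-2,0)})$. This gives (b).

For a noise term, Taylor expansion at $z$ shows that the coefficients of degree $r\geq0$ are $O(\sqrt{\epsilon_\nu}\,\alpha^{1-r})$ in $L_\nu$ and $O(\epsilon_\nu\alpha^{2-r})$ in the Hamiltonian. Together with~\eqref{eq:contrib} and the first bound in~\eqref{eq:monomial}, this gives (c).

Under~\eqref{eq:gentle}, the positive powers of $\alpha$ in these coefficients can be replaced by $1$. Each monomial of $L_\nu$ then maps $\phi$ to a vector of norm at most $C\sqrt{\epsilon_\nu(\bar N_{S_\nu}+1)}$. Each monomial of the Hamiltonian has expectation at most $C\epsilon_\nu(\bar N_{S_\nu}+1)$ in modulus. The first claim of (d) follows from~\eqref{eq:contrib}. The second follows from the definition of $\mathcal Q_\theta$ and from $(L^\dagger L)_\theta=(L_{-\theta})^\dagger L_\theta$.
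\end{proof}

The ideal gates and the measurements commute with $G_\theta$. For preparations, Jensen's inequality gives
\begin{equation}\label{eq:prep}
\langle\phi_M,e^{\theta_jN_j}\phi_M\rangle\leq e^{\theta_j}.
\end{equation}
A round of preparations therefore multiplies $\Tr(G_\theta\sigma)$ by at most $e^{|\theta|}$.

\begin{lemma}\label{lem:local}
The state $\sigma$ of the reduced model, record included, satisfies at all times
\[
\Tr(e^{N_j}\sigma)\leq\exp\bigl(C+C(\epsilon+\tau^{-1})\alpha^2\bigr),\qquad 1\leq j\leq n.
\]
\end{lemma}
\begin{proof}
Given a weight $\theta'\in[0,1]^n$ at time $t'$ of a layer, set
\[
\theta_B(t)=e^{-(t'-t)/8}\max_{i\in B}\theta'_i,\qquad 0\leq t\leq t'.
\]
Then $G_{\theta'}\leq G_{\theta(t')}$ and $|\theta(t)|\leq3e^{-(t'-t)/8}|\theta'|$. Note that $\sum_\nu\epsilon_\nu\theta_\nu\leq\epsilon|\theta|$ and $N_B\leq3\alpha^2$. By Lemma~\ref{lem:weight}(a)--(c), we may apply~\eqref{eq:gronwall} with $E=C(\epsilon+\tau^{-1})\alpha^2|\theta(t)|$. Hence
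\[
\Tr\bigl(G_{\theta'}\sigma(t')\bigr)\leq e^{C(\epsilon+\tau^{-1})\alpha^2|\theta'|}\Tr\bigl(G_{\theta(0)}\sigma(0)\bigr).
\]
For a complete layer and large $\tau_0$, we have $|\theta(0)|\leq|\theta'|/2$.

Start with the indicator of $j$ and iterate backwards, using~\eqref{eq:prep} between layers. The successive values of $|\theta'|$ have a bounded sum. At the initial time every $G_\theta$ has expectation $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bias}]
Take $c=\mu^2/5$. We may assume $ne^{-c\alpha^2}\leq2$, so Lemma~\ref{lem:iso} applies. For small $\epsilon_0$ and large $\tau_0$, Lemma~\ref{lem:local} gives
\[
\Tr(1_{N_j>M-2\Delta}\,\sigma)\leq Ce^{-\mu^2\alpha^2/2}.
\]
Consider one term of the generator, and let $P'$ project onto $N_j\leq M-2\Delta$ for all modes $j$ on which it acts. Its versions in $\mathcal L^s$ and $\mathcal L_M$ agree on $P'\sigma P'$. On truncated states both have norm at most $C\alpha^2$, or $C\epsilon_\nu\alpha^2$ for a noise term. Since $\|\sigma-P'\sigma P'\|_1\leq2\Tr((1-P')\sigma)^{1/2}$ and $\sum_\nu\epsilon_\nu\leq n\epsilon$,
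\begin{equation}\label{eq:defect}
\|W(\mathcal L^s-\mathcal L_M)(\sigma)W^\dagger\|_1\leq Cn\alpha^2e^{-\mu^2\alpha^2/4}.
\end{equation}

By~\eqref{eq:intertwine}, $W\sigma W^\dagger$ solves the physical equation up to the residual~\eqref{eq:defect}. The cutoff $\Lambda$ adds a residual that tends to zero as $\Lambda\to\infty$, uniformly in time and in the input, because all photon-number moments of $W\sigma W^\dagger$ are bounded. The physical propagator contracts the trace norm. By Duhamel's formula, the distance from the physical state $\rho$ to $W\sigma W^\dagger$ grows by at most $Cn\tau\alpha^2e^{-\mu^2\alpha^2/4}$ in each layer.

Measurements do not increase this distance, since $J_jW(0)=W(0)X_j$. Each preparation adds at most $Ce^{-M/2}$, by Lemma~\ref{lem:iso} and $\|\phi-\phi_M\|\leq Ce^{-M/2}$. By the same lemma, normalizing the input and replacing $W(0)$ by $(I\otimes\iota)^{\otimes n}$ at the end cost at most $Cne^{-\alpha^2/2}$. It remains to trace out everything but the record and the qubits, and to take $\alpha_0$ large.
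\end{proof}

\section{Locality of the phase errors}

\subsection{Main result}

A \emph{location} is a block in a layer, a preparation or a measurement. A \emph{fault pattern} $f$ inserts products of $Z$ operators before some gates and after some preparations, and flips some reported outcomes. Let $C_{y,f}$ be the operator applied by the ideal qubit circuit when $f$ is inserted and the record is $y$. Discarded qubits are set aside rather than traced out. After purification, a dephased execution is an isometry
\begin{equation}\label{eq:paths}
\mathbf V=\sum_{y,f}\ket y\otimes C_{y,f}\otimes e_{y,f},
\end{equation}
with auxiliary vectors $e_{y,f}$ that need not be orthogonal.

We call the execution \emph{$\eta$-local} if $\mathbf V=\sum_F\mathbf V_F$, where $F$ runs over the sets of locations, each $\mathbf V_F$ has the form~\eqref{eq:paths} with patterns supported in $F$, and
\begin{equation}\label{eq:etalocal}
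\Bigl\|\sum_{F'\supseteq F}\mathbf V_{F'}\Bigr\|\leq\eta^{|F|}\qquad\text{for every }F.
\end{equation}
This is the local noise condition of~\cite{AGP,AKP}, restricted to phase errors. Since $\eta$ is an amplitude, it is $\eta^2$ that corresponds to an error probability.

\begin{theorem}[Local phase noise]\label{thm:local}
After increasing $\tau_0$, let $\alpha\geq\alpha_0$ and $\tau\geq\tau_0$. Let the noise be gentle, of strength $\epsilon$ with $0<\epsilon\tau\leq4^{-k}$. Then the execution in Theorem~\ref{thm:bias} is $\eta$-local with
\[
\eta=C\bigl(\tau^{-1/2}+(\epsilon\tau)^{1/(2k)}+p^{1/2}\bigr).
\]
\end{theorem}

The bound does not depend on $\alpha$, $n$ or $T$. For single-mode noise, $\tau=\epsilon^{-1/2}$ and $p=O(\sqrt\epsilon)$, it gives $\eta^2=O(\sqrt\epsilon)$. This is the $\sqrt{\kappa_1/\kappa_2}$ law predicted for a single gate in~\cite{GM19,Cham}.

\subsection{An isolated block}

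Given operators $K(t),L_i(t)$ on the truncated space, let $\Phi(t,t')$ be the propagator of $K$. Let $\mathcal F$ be the $L^2$ space of finite sequences $(t_1,i_1),\dots,(t_r,i_r)$ with $0<t_1<\dots<t_r<2\tau$. Define a map $V$ from the truncated space to its tensor product with $\mathcal F$ by
\begin{equation}\label{eq:dilation}
(V\phi)(t_1,i_1,\dots,t_r,i_r)=\Phi(2\tau,t_r)L_{i_r}(t_r)\Phi(t_r,t_{r-1})\cdots L_{i_1}(t_1)\Phi(t_1,0)\phi .
\end{equation}
By the Dyson series, $\Tr_{\mathcal F}(V\sigma V^\dagger)$ is the solution at time $2\tau$ of the equation considered in Section~2.3. For $\mathcal L_M$, this gives the isometry $V(x)$ in~\eqref{eq:diag}.

The space $\mathcal F$ is a tensor product over jump labels and over time intervals. The map $V$ factorizes accordingly over noninteracting subsystems and over successive intervals. A jump operator equal to zero leaves its factor in the vacuum $\Omega$, the empty sequence. Under the hypothesis of~\eqref{eq:gronwall},
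\begin{equation}\label{eq:Vnorm}
\|G_{\theta(2\tau)}^{1/2}VG_{\theta(0)}^{-1/2}\|^2\leq\exp\int_0^{2\tau}E .
\end{equation}

Let $V_B^0(x)$ be the map~\eqref{eq:dilation} for the block $B$ without noise, and write $\|Y\|_B=\|e^{N_B/2}Ye^{-N_B/2}\|$.

\begin{lemma}\label{lem:block}
There is an operator $V_B^{\rm ref}$, independent of $x$, such that $\|V_B^0(x)-V_B^{\rm ref}\|_B\leq C\tau^{-1/2}$.
\end{lemma}
\begin{proof}
Write $V_B^0=V''(1)V'$. Here $V'$ describes the refreshing period and does not depend on $x$, while $V''(\xi)$ describes the gate with $H_B^s$ multiplied by $\xi\in\mathbb C$. Take $\theta_B=1$. For $|\xi|\leq\sqrt\tau$ and large $\tau_0$, Lemma~\ref{lem:weight}(a),(b) gives
\[
\langle\phi,\mathcal Q_\theta\phi\rangle\leq-\tfrac18\bar N_B+C\tau^{-1/2}\bigl(\bar N_B+\bar N_B^{1/2}\bigr)\leq C/\tau .
\]
Hence $\|V''(\xi)\|_B\leq C$ on this disk, and likewise $\|V'\|_B\leq1$. Since $V''$ is entire, Cauchy's estimate yields $\|V''(1)-V''(0)\|_B\leq C\tau^{-1/2}$.

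Let $P_0$ project onto $N_B=0$. All $L_j$ annihilate its range, so $V''(0)P_0=P_0\otimes\Omega$. Thus $V_B^{\rm ref}=V''(0)P_0V'$ is independent of $x$, and
\[
V_B^0-V_B^{\rm ref}=\bigl(V''(1)-V''(0)\bigr)V'+V''(0)(1-P_0)V'.
\]
During the refreshing period, Lemma~\ref{lem:weight}(a) shows that the adjoint generator maps $e^{N_B}-1$ to an operator bounded above by $-\frac18N_Be^{N_B}\leq-\frac18(e^{N_B}-1)$. As $e^{N_B}(1-P_0)\leq2(e^{N_B}-1)$, we obtain $\|(1-P_0)V'\|_B^2\leq2e^{-\tau/8}$.
\end{proof}

\subsection{Fault expansion of a layer}

Give each block of a layer one of three labels: $\mathsf c$ (coupled), $\mathsf d$ (decoupled) or $\mathsf r$ (reference). To a labelling we associate the tensor product of
\begin{itemize}
\item the map~\eqref{eq:dilation} for $\mathcal E$ and the coupled blocks, in which every noise term that meets another block is set to zero;
\item $V_B^0(x)$ for each decoupled block, and $V_B^{\rm ref}$ for each reference block.
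\end{itemize}
Extend this assignment multilinearly to formal combinations of labels. The constant labelling $\mathsf c$ gives $V(x)$.

For a set $F$ of blocks, let $V_F$ have the label $\mathsf c-\mathsf r$ on $F$ and $\mathsf r$ elsewhere. It depends on $x$ only through the bits in the blocks of $F$. So $\sum_x\ket x\bra x\otimes V_F(x)$ expands into products of $Z$ operators on those blocks.

The sum $\sum_{F'\supseteq F}V_{F'}$ has the label $\mathsf c-\mathsf r$ on $F$ and $\mathsf c$ elsewhere. In particular $\sum_FV_F=V$. Writing $\mathsf c-\mathsf r=(\mathsf c-\mathsf d)+(\mathsf d-\mathsf r)$, we obtain
\begin{equation}\label{eq:split}
\sum_{F'\supseteq F}V_{F'}=\sum_{F=F_1\sqcup F_2}Y_{F_1,F_2},
\end{equation}
where $Y_{F_1,F_2}$ has the label $\mathsf c-\mathsf d$ on $F_1$, $\mathsf d-\mathsf r$ on $F_2$, and $\mathsf c$ elsewhere.

\begin{lemma}\label{lem:layer}
Let $\eta_0=\tau^{-1/2}+(\epsilon\tau)^{1/(2k)}$. For every $F=F_1\sqcup F_2$ and $\theta^{\rm out}\in[0,1]^n$, there is $\theta^{\rm in}\in[0,1]^n$, independent of $x$ and of the record, such that
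\[
|\theta^{\rm in}|\leq\tfrac12|\theta^{\rm out}|+C|F|,\qquad
\|G_{\theta^{\rm out}}^{1/2}\,Y_{F_1,F_2}\,G_{\theta^{\rm in}}^{-1/2}\|\leq e^{|\theta^{\rm out}|}(C\eta_0)^{|F|}.
\]
\end{lemma}
\begin{proof}
Each $B\in F_2$ contributes a tensor factor $V_B^0-V_B^{\rm ref}$. Put $\theta^{\rm in}=1$ on these blocks. By Lemma~\ref{lem:block}, each factor then has weighted norm at most $C\tau^{-1/2}$. From now on we remove these blocks and the noise terms that meet them.

For $\zeta\in\mathbb C^{F_1}$, multiply $K_\nu$ and $L_\nu$ by the product of the $\zeta_B$ over the blocks $B\in F_1$ that meet $S_\nu$. Let $V(\zeta)$ be the resulting map~\eqref{eq:dilation}, which is entire in $\zeta$. The value $\zeta_B=1$ corresponds to the label $\mathsf c$, and $\zeta_B=0$ to $\mathsf d$. The remaining factor of $Y_{F_1,F_2}$ is therefore the sum of those Taylor coefficients of $V(\zeta)$ that have positive degree in every variable. We bound $V(\zeta)$ on the polydisk of radius
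\[
R=(\epsilon\tau)^{-1/(2k)}\geq2 .
\]

Let $\omega_{BB'}$ be the sum of the $\epsilon_\nu$ such that $S_\nu$ meets both $B$ and $B'$. This matrix is symmetric, with row sums at most $3k\epsilon$. On the polydisk, Lemma~\ref{lem:weight}(a),(b),(d) gives
\[
\mathcal Q_\theta\leq\sum_B\Bigl(-\tfrac18\theta_BN_B+(\Gamma\theta+v)_B(N_B+1)\Bigr),
\qquad\Gamma=C(\omega+\tau^{-1}I),\quad v=CR^{2k}\omega\mathbf 1_{F_1},
\]
where vectors are now indexed by blocks. Recall that $\epsilon\leq1/\tau$ and $R^{2k}\epsilon=1/\tau$. For large $\tau_0$, the matrix $\Gamma$ has norm at most $1/16$ on both $\ell^1$ and $\ell^\infty$, and
\[
\|v\|_{\ell^\infty}\leq1/16,\qquad\|v\|_{\ell^1}\leq C|F_1|/\tau .
\]

Solve $\dot\theta=\frac18\theta-\Gamma\theta-v$ backwards from $\theta_B(2\tau)=\max_{j\in B}\theta_j^{\rm out}$:
\[
\theta(2\tau-s)=e^{s(\Gamma-1/8)}\theta(2\tau)+\int_0^se^{s'(\Gamma-1/8)}v\,\mathrm ds'.
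\]
The matrix $e^{s(\Gamma-1/8)}$ has nonnegative entries and norm at most $e^{-s/16}$ on both spaces. Hence $0\leq\theta_B\leq1$ throughout, and
\[
\|\theta(2\tau-s)\|_{\ell^1}\leq e^{-s/16}|\theta^{\rm out}|+16\|v\|_{\ell^1}.
\]
Set $\theta_j^{\rm in}=\theta_B(0)$ for $j\in B$. The first claim follows once $3e^{-\tau/8}\leq1/2$.

With this choice, the terms proportional to $N_B$ cancel in~\eqref{eq:gronwall}. We may take $E=\|\Gamma\theta+v\|_{\ell^1}$, whose integral is at most $|\theta^{\rm out}|+4\tau\|v\|_{\ell^1}$. By~\eqref{eq:Vnorm}, the weighted norm of $V(\zeta)$ is at most $e^{|\theta^{\rm out}|+C|F_1|}$ on the polydisk. Cauchy's estimates bound the required sum of coefficients by this quantity times $(R-1)^{-|F_1|}\leq(2/R)^{|F_1|}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Expand each layer as $\sum_FV_F$. Purify each measurement and each preparation of $\ket+$ as
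\[
\sqrt{1-p}\;(\text{correct isometry})\otimes\ket0+\sqrt p\;(\text{faulty isometry})\otimes\ket1.
\]
A preparation of $\ket0$ has no faulty part. Multiplying out these expansions defines $\mathbf V_F$.

Fix $F$, and let $F^l$ be its set of blocks in layer $l$. The sum in~\eqref{eq:etalocal} is a time-ordered product. Layer $l$ enters it through~\eqref{eq:split} for the set $F^l$. Measurements and preparations in $F$ enter through their faulty parts, and the others through their full isometries. Expanding the splittings in~\eqref{eq:split} gives at most $2^{|F|}$ products.

For each product, start with $\theta^T=0$. Define $\theta^{l-1}$ from $\theta^l$ by Lemma~\ref{lem:layer}, and keep the weight unchanged between layers. Since $|\theta^{l-1}|\leq\frac12|\theta^l|+C|F^l|$, we have
\[
\sum_l|\theta^l|\leq C|F|.
\]
The weights do not depend on $x$ or on the record, so the bounds of the lemma also hold for the direct sums over these variables. By~\eqref{eq:prep}, the measurements and preparations following layer $l$ have weighted norm at most $e^{|\theta^l|}$, times $\sqrt p$ for each of them in $F$. The weight $G_{\theta^0}$ fixes the initial gauge vacuum. The product therefore has norm at most
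\[
\exp\Bigl(2\sum_l|\theta^l|\Bigr)\bigl(C\eta_0+\sqrt p\bigr)^{|F|}\leq\bigl(C(\eta_0+\sqrt p)\bigr)^{|F|}.
\]
Summing over the products proves~\eqref{eq:etalocal}.
\end{proof}

\section{Thresholds}

\subsection{Main results}

Hadamard and Toffoli gates are universal for quantum computation~\cite{Shi}.

\begin{theorem}[Universal computation]\label{thm:univ}
There exist $\tau,\epsilon_*,p_*>0$, depending only on $k,\Delta$, with the following property. Consider a circuit of Hadamard and Toffoli gates of width $n_0$ and depth $T_0$, applied to $\ket0^{\otimes n_0}$ and measured in the computational basis. Let $\delta\in(0,1)$ and $\lambda=2+\log(n_0T_0/\delta)$. There is a cat-qubit circuit with
\[
n\leq Cn_0\lambda^5,\qquad T\leq CT_0\log\lambda,
\]
which samples its output distribution within total variation distance $\delta$, for every $\alpha^2\geq C\lambda$, every gentle noise of strength $\epsilon_*$ and every $p\leq p_*$. This circuit corrects only phase errors.
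\end{theorem}

That circuit uses gates between distant modes. We also treat the nearest-neighbour memory of~\cite{GM19,GM21}. The repetition code of length $d$ has codewords $\ket{\pm_L}=\ket\pm^{\otimes d}$. In one \emph{round}, for each $i<d$, an ancilla is prepared in $\ket+$, controls a CNOT onto qubit $i$ and then one onto qubit $i+1$, and is measured. As usual, the final qubit state is assessed by one perfect round followed by minimum-weight decoding.

\begin{theorem}[Repetition cat code]\label{thm:memory}
The constants $\tau,\epsilon_*,p_*$ can be chosen so that the following also holds, for the same noise and $p$, all $\alpha\geq\alpha_0$ and all $d\geq C$. After $T_0$ rounds, the decoded state differs from the encoded one in trace norm by at most
\[
CT_0\Bigl(d\,e^{-c\alpha^2}+e^{-d/(\log d)^{60}}\Bigr).
\]
\end{theorem}

By Theorem~\ref{thm:local}, we can make $\eta$ smaller than any prescribed constant by fixing $\tau$ large, and then $\epsilon_*$ and $p_*$ small. By Theorem~\ref{thm:bias}, it then suffices to treat an $\eta$-local dephased execution. This last step concerns qubits only and combines known methods, which we credit as they appear. Related thresholds for coherent qubit noise are obtained in~\cite{TK,Han,SS}.

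\subsection{Sums over fault patterns}

A function $g$ on sets of locations has a unique expansion $g(F)=\sum_{I\subseteq F}\hat g(I)$. Put $|g|_\eta=\sum_I|\hat g(I)|\eta^{|I|}$. By~\eqref{eq:etalocal},
\begin{equation}\label{eq:badnorm}
\Bigl\|\sum_Fg(F)\mathbf V_F\Bigr\|\leq|g|_\eta .
\end{equation}
The \emph{size} of an event is $|g|_\eta$ for its indicator $g$. All bad events below are increasing in $F$. If $F$ avoids one, so does every pattern occurring in $\mathbf V_F$. The next lemma is the inclusion--exclusion bound of~\cite{AGP}.

\begin{lemma}\label{lem:ie}
Consider $m$ events that depend on disjoint sets of locations and have sizes $\beta_i\leq\beta$. Their union has size at most $e^{\sum_i\beta_i}-1$. For an integer $s\geq1$, the event that at least $s$ of them occur has size at most $\binom ms\beta^s(1+\beta)^{m-s}$. This is at most $e^{-s}$ if $m\beta\leq e^{-2}$.
\end{lemma}
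\begin{proof}
The norm $|\cdot|_\eta$ is multiplicative on functions of disjoint sets of locations. The union has indicator $1-\prod_i(1-g_i)$. The second event has indicator $\sum_{r\geq s}(-1)^{r-s}\binom{r-1}{s-1}e_r(g_1,\dots,g_m)$, where $e_r$ is the elementary symmetric polynomial. Its size is at most $\sum_r\binom rs\binom mr\beta^r=\binom ms\beta^s(1+\beta)^{m-s}$.
\end{proof}

\subsection{Encoded operations}

We use repetition codes whose length $m$ is a power of $2$. For each $m$, fix a graph on $m$ vertices whose edge boundaries satisfy
\[
|\partial e|\geq h_0\min(|e|,m-|e|)\qquad\text{for every vertex set }e.
\]
Such graphs exist with $h_0>0$ and a bound on the degree that are independent of $m$~\cite{HLW}. They allow single-shot correction in the sense of~\cite{Bom}. A \emph{correction} measures $X_iX_j$ along every edge, using one ancilla per edge as above. It then applies $Z^{\hat e}$, where $|\hat e|\leq m/2$ and $\partial\hat e$ is as close as possible to the reported syndrome.

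A \emph{stage of length $m$} acts on at most three codewords. It performs one of the following operations, followed by a correction of each output codeword, of length $m$.
\begin{enumerate}
\item The identity, $X_L=X_1$, $Z_L=Z^{\otimes m}$, or the transversal CNOT.
\item Doubling, from length $m/2$: fresh qubits in $\ket+$ control a transversal CNOT onto the codeword.
\item Halving, from length $2m$: one half controls a transversal CNOT onto the other and is discarded.
\item For $m=1$, the gate CCZ.
\item Preparation of $\ket+^{\otimes m}$ or $\ket0^{\otimes m}$, standing for $\ket{+_L}$ or $\ket{0_L}$; or measurement of $X_L$ by majority vote.
\end{enumerate}
In the $X$ basis, CNOT acts as $\ket{s,s'}\mapsto\ket{ss',s'}$, so doubling and halving preserve the logical state. After padding, every stage takes the same constant number of layers and has at most $C_0m$ locations, with $C_0$ absolute.

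A stage is \emph{good} if it has fewer than $\varrho m$ faulty locations, and \emph{bad} otherwise. A codeword is \emph{clean} if it carries an error $Z^e$ with $|e|\leq m/20$.

\begin{lemma}\label{lem:stage}
For a small absolute constant $\varrho>0$, the following holds for each fault pattern and record.
\begin{enumerate}
\item[(a)] Whatever the faults and the incoming $Z$ errors, a stage of type 1--4 performs its logical operation up to a product of $Z$ operators. If it is good, its outputs are clean up to logical $Z_L$ errors.
\item[(b)] A good stage of any type with clean inputs performs its logical operation correctly and has clean outputs.
\end{enumerate}
\end{lemma}
\begin{proof}
All gates used conjugate products of $Z$ operators to such products. For types 1--4, the syndromes and the states of the discarded qubits are then determined by the errors, independently of the logical state. This proves the first claim of (a).

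Suppose that the stage has $r<\varrho m$ faults, and let $e$ be the error on a codeword when its correction starts. The depth is bounded, so the reported syndrome differs from $\partial e$ on $O(r)$ edges. By the choice of $\hat e$, we get $|\partial(e+\hat e)|=O(r)$. Thus $e+\hat e$ or its complement has weight $O(r)$. Faults during the correction add weight $O(r)$. This completes (a) for small $\varrho$.

With clean inputs, $|e|\leq m/10+O(r)\leq m/4$. The complement of $e+\hat e$ then has weight at least $m/4$, which rules out a logical error. Majority votes are correct by the same bound on $|e|$. The one exception to this bound is $\ket0^{\otimes m}$, which is a superposition of the states $Z^e\ket{0_L}$. In that case the pattern and the record determine $\partial e$, and a logical error is harmless because $Z_L\ket{0_L}=\ket{0_L}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
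Store each logical qubit at length $d=2^r$, and let waiting codewords undergo identity stages. A Hadamard gate is obtained by applying CZ between the qubit and a fresh $\ket+$, measuring $X$ on the former, and applying a conditional $X$ to the latter. The gate CZ is CCZ with one input in $\ket1$, and Toffoli is CCZ conjugated by a Hadamard gate. So only a reliable CCZ is missing. As in~\cite{AP}, we build it from an unreliable operation and the reliable ones of Lemma~\ref{lem:stage}.

A \emph{level-$0$ gate} halves three codewords down to length $1$, applies CCZ, and doubles them back to length $d$. It is \emph{spoiled} if one of its stages of length less than $d$ is bad.

For higher levels we use the $15$-qubit code, on which CCZ is transversal~\cite{PR}. Its codeword for $x\in\mathbb F_2$ is the uniform superposition of the value tables on $\mathbb F_2^4\setminus\{0\}$ of the affine functions $f$ with $f(0)=x$. Transversality holds because a cubic polynomial sums to zero over $\mathbb F_2^4$. The code is encoded by CNOT gates from ancillas in $\ket0$ and four ancillas in $\ket+$. Undoing the encoding and measuring $X$ on these four gives the Hamming syndrome, which identifies any single $Z$ error.

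A \emph{level-$l$ gate} encodes three logical qubits in this code, applies $15$ gates of level $l-1$, and decodes with the appropriate $Z_L$ corrections. Encoding and decoding use stages of length $d$. The gate is \emph{spoiled} if at least two of the $15$ are. Suppose that all stages of length $d$ are good. By Lemma~\ref{lem:stage} and induction, a gate of any level then performs CCZ up to logical $Z_L$ errors and has clean outputs. It makes no logical error unless it is spoiled.

We use gates of level $r$. Each needs $O(15^rd)=O(d^5)$ modes and $O(r)$ layers, so $n=O(n_0d^5)$ and $T=O(T_0\log d)$.

By Lemma~\ref{lem:ie}, the event that a stage of length $m$ is bad has size at most $(4^{C_0}\eta^\varrho)^m$. Take $\eta$ so small that $4^{C_0}\eta^\varrho\leq10^{-4}$. A level-$0$ gate has at most two stages of each length. The sizes $\beta_l$ of the events ``spoiled'' therefore satisfy
\[
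\beta_0\leq10^{-3},\qquad
\beta_l\leq105\beta_{l-1}^2(1+\beta_{l-1})^{13}\leq200\beta_{l-1}^2,
\]
and so $\beta_r\leq5^{-d}$. Let \emph{failure} mean that some stage of length $d$ is bad or some gate of level $r$ is spoiled. These events involve disjoint sets of locations, so failure has size at most $\beta_*=\exp(CnT5^{-d})-1$.

Include a last layer of Hadamard gates, so that the readout is in the $X$ basis, and let $\Psi_L$ be the ideal encoded state before readout. By~\eqref{eq:badnorm}, the actual state is within distance $\beta_*$ of the subspace of vectors $\sum_eZ^e\Psi_L\otimes v_e$, with $e$ clean on every codeword and $v_e$ arbitrary. The vectors $Z^e\Psi_L$ have disjoint supports in the $X$ basis. On this subspace, measuring all qubits and taking majorities therefore gives the ideal distribution, unless some codeword has at least $d/4$ misreported outcomes. That has probability at most $n_02^dp^{d/4}$.

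With Theorem~\ref{thm:bias}, the total error is at most
\[
C\beta_*+n_0(2p_*^{1/4})^d+nT\tau e^{-c\alpha^2}.
\]
This is at most $\delta$ if $p_*\leq4^{-4}$, $d$ is of order $\lambda$ with a large enough constant, and $\alpha^2\geq C\lambda$.
\end{proof}

\subsection{The nearest-neighbour memory}

\begin{proof}[Proof of Theorem~\ref{thm:memory}]
The decoding graph is a square lattice of width $d$. Its horizontal edges represent $Z$ errors on the data and its vertical edges represent wrong outcomes. A fault pattern produces an edge set $E$, each edge of which is within bounded distance of a faulty location. The decoder chooses a smallest set $\hat E$ with the same syndrome. If it makes a logical error, then $E+\hat E$ contains a self-avoiding path $\gamma$ joining the two sides~\cite{DKLP}. We have $|\gamma|\geq d$, and $|\gamma\cap E|\geq|\gamma|/2$ by minimality of $\hat E$. We exclude such paths by a hierarchical sparseness condition, in the manner of~\cite{AB}.

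Let $\ell_0$ be a large integer and $\ell_{i+1}=\ell_i^4$. Let $K$ be the least index with $\ell_K\geq(\log d)^5$. For large $d$ we have $\ell_K\leq(\log d)^{20}$. Tile space-time by nested squares of sides $\ell_0,\dots,\ell_K$, and group the largest into \emph{top squares} of side $\ell_K\lfloor d/\ell_K\rfloor\in[d/2,d]$. Declare bad
\begin{itemize}
\item a square of side $\ell_0$ that contains a faulty location;
\item a square of side $\ell_{i+1}$, $i<K$, with at least $\ell_i$ bad children;
\item a top square with at least $d/\ell_K^3$ bad children.
\end{itemize}

Suppose that no top square is bad. Then every fault lies in a bad square whose parent is not bad. A path with $|\gamma|\geq d$ comes within bounded distance of $O(|\gamma|/\ell)$ squares of any side $\ell\leq d$. A bad square of side $\ell_i$ accounts for $O(\ell_i^2)$ edges. Hence
\[
|\gamma\cap E|\leq C\sum_{i<K}\frac{|\gamma|}{\ell_{i+1}}\,\ell_i\,\ell_i^2
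+C\,\frac{|\gamma|}d\,\frac d{\ell_K^3}\,\ell_K^2
\leq C|\gamma|\sum_{i\geq0}\frac1{\ell_i}<\frac{|\gamma|}2
\]
for large $\ell_0$, and decoding succeeds.

We claim that badness of a square of side $\ell_i$ has size at most $\exp(-\ell_i^{1/4})$. For $i=0$ this holds when $\eta$ is small. The induction step is Lemma~\ref{lem:ie}, since there are $\ell_i^6$ children and $\ell_i^6\exp(-\ell_i^{1/4})\leq e^{-2}$ for large $\ell_0$. For large $d$ we also have $d^2\exp(-\ell_K^{1/4})\leq e^{-2}$. Badness of a top square therefore has size at most $\exp(-d/\ell_K^3)\leq\exp(-d/(\log d)^{60})$.

There are $O(T_0)$ top squares. If none is bad, the decoded vector is the initial logical state tensored with a vector of the other systems. Lemma~\ref{lem:ie} and~\eqref{eq:badnorm} bound the remaining part of the vector, which gives the second term in the theorem. Theorem~\ref{thm:bias} gives the first.
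\end{proof}

\end{document}
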